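\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fu}{\mathfrak{u}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{main}{Theorem \ref{main}}
\theoremstyle{remark}
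\newtheorem{rem}[thm]{Remark}

\title{Eisenstein Hecke algebras and the ranks of $2$-class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $2$-adic Eisenstein Hecke algebra attached to a Dirichlet character of odd order is exponentially large in the rank of the corresponding eigenspace of the class group. We deduce, unconditionally, that this eigenspace and its Iwasawa module are generated by at most $\log_9N+O(\log\log N)$ elements, where $N$ is the conductor.
\end{abstract}

\maketitle

\section{Introduction}

Wake \cite{wake1,wake2} has shown that complicated class groups give rise to complicated Eisenstein Hecke algebras. The Hecke algebra fails to be Gorenstein when two particular eigenspaces of the class group are both non-zero, and a weak Gorenstein property is equivalent to weak forms of the conjectures of Sharifi and Greenberg.

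One would like to turn this around, and to control class groups by proving that Hecke algebras are simple. The difficulty is that the Gorenstein properties are as hard to establish as the conjectures they encode. There is, however, one sense in which a Hecke algebra is known to be simple: its rank is at most the dimension of a space of modular forms.

In this paper we show that, at the prime $2$, this is enough to give strong unconditional information. We prove that an eigenspace of rank $r$ forces about $9^r$ cuspidal eigenforms to be congruent to an Eisenstein series.

\subsubsection{Notation}
Let $\chi\ne1$ be a Dirichlet character of odd order and conductor $N$, with values in $\overline{\Q}_2$. Then $N$ is odd. Let $\sO=\Z_2[\chi]$ and $k=\sO/2\sO$. Let $\Sigma$ consist of $\infty$ and the primes dividing $2N$, and let $G$ be the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma$. We put
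$$
h(\chi)=\dim_kH^1(G,k(\chi)).
$$
This is an upper bound for the rank of the $\chi$-eigenspace of the $2$-class group of the field cut out by $\chi$ (see Section \ref{applications}).

Consider the $\sO$-algebra generated by the operators $T(\ell)$, for $\ell\nmid2N$, acting on $S_2(\Gamma_0(32N),\chi)$. Let $\h_\chi$ be its \emph{Eisenstein component}, on which every $T(\ell)-1-\ell\chi(\ell)$ is topologically nilpotent. The $\sO$-rank of $\h_\chi$ is the number of systems of eigenvalues in this space that are congruent to the Eisenstein system.

\subsection{Statement of results}

\subsubsection{The size of the Hecke algebra} Our main result is the following.

\begin{thm}\label{main}
There is an absolute constant $c_0>0$ such that, for every $\chi$,
$$
\rank_\sO\h_\chi\ \ge\ c_0\,\frac{9^{h(\chi)}}{(h(\chi)+1)^{39}}.
$$
\end{thm}

\begin{rem}
No assumption is made on $\chi(2)$, on the primes dividing $N$, or on any $L$-value. The number $9$ is the growth rate of the degree of the conormal variety to the matrices of rank one.
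\end{rem}

Theorem \ref{main} is proved in Section \ref{proof section}.

\subsubsection{Class groups and Iwasawa modules}
The space $S_2(\Gamma_0(32N),\chi)$ has dimension $O(N\log\log N)$. Theorem \ref{main} therefore has the following immediate consequence.

\begin{thm}\label{log thm}
We have $h(\chi)\le\log_9N+O(\log\log N)$, with an absolute implied constant.
\end{thm}

\begin{cor}\label{gen cor}
Let $K\neq\Q$ be an abelian field of odd degree and conductor $f$. Let $X$ be the Galois group of the maximal unramified abelian pro-$2$ extension of $K_\infty=K(\mu_{2^\infty})$. Then the $\Z_2[\Gal(K/\Q)]$-module $\Cl(K)\otimes\Z_2$ and the $\Z_2[[\Gal(K_\infty/\Q)]]$-module $X$ are each generated by at most $\log_9f+O(\log\log f)$ elements.
\end{cor}

Since $9>4$, the bound is still better than Minkowski's after it is summed over all characters.

\begin{cor}\label{torsion cor}
Suppose that $\rank_\sO\h_\chi\ll_\epsilon N^{\delta+\epsilon}$ for all $\chi$. Then
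$$
\#\Cl(K)[2]\ll_\epsilon|\Disc K|^{\delta\log2/\log9+\epsilon}
$$
for all abelian fields $K$, uniformly in the degree. In particular, this holds with $\delta=1$, where the exponent is $0.3154\ldots+\epsilon$.
\end{cor}

The two corollaries are proved in Section \ref{applications}.

\subsection{Relation to known results and conjectures}

\subsubsection{Cyclicity}
Greenberg's conjecture predicts that each eigenspace of $X$ is cyclic up to a finite error; see \cite[Section 1.2]{wake2} for the statements at primes $p\ge5$. For such primes, Wake and Wang-Erickson \cite{wwe} showed that Greenberg's conjecture implies the weak Gorenstein property, and Ohta \cite{ohta} proved that Sharifi's map $\Upsilon$ is an isomorphism. Guo and Tao \cite{gt} prove cyclicity for certain characters of small order and conductor $p$, for a density one set of primes $p$.

For a general $\chi$, the classical bound for the rank comes from the size of the class number. If $\chi$ has order $m$, it is $O(m\log N/[k:\F_2])$, and $m$ may be as large as $(N-1)/2$. Theorem \ref{log thm} removes the dependence on $m$.

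We do not prove Greenberg's conjecture or Wake's. We bound the number of generators by a logarithm, not by $1$, and we work only at the prime $2$.

\subsubsection{Torsion in class groups}
For fields of degree $n$, Minkowski's bound gives the exponent $1/2$ for $\#\Cl(K)[2]$. Ellenberg and Venkatesh \cite{ev} obtained $1/2-1/(4n-4)$ under GRH. Bhargava, Shankar, Taniguchi, Thorne, Tsimerman and Zhao \cite{bstttz} obtained $1/2-1/(2n)$ unconditionally, and $0.2785$ for $n=3,4$. Corollary \ref{torsion cor} improves these exponents for abelian fields of degree at least $5$. It also shows that the conjectural bound $|\Disc K|^\epsilon$ for abelian fields would follow if the Eisenstein components had rank $N^{o(1)}$.

\subsubsection{The method}
The off-diagonal entries of the Galois representation over the Hecke algebra generate modules $B$ and $C$ whose product is the Eisenstein ideal. This construction goes back to Ribet, Mazur--Wiles and Wiles; see \cite{bc} for the general theory. The two modules are related to $\chi$ and $\chi^{-1}$. At the prime $2$, reflection shows that these two characters have almost the same amount of cohomology.

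We add auxiliary primes to the level and patch, following Taylor--Wiles \cite{tw} and Diamond \cite{diamond}. Patching for reducible residual representations was introduced by Skinner and Wiles \cite{sw}. Our primes do not kill a Selmer group, and we prove no modularity theorem. We choose them so that $B$ and $C$ satisfy relations given by a generic matrix and its transpose. The computation of such relations by cup products is in the spirit of \cite{llsww}. The relations force the patched algebra to have large Hilbert--Samuel multiplicity, and this multiplicity is a lower bound for the number of forms at the original level.

\subsection{Conventions}
Cochains are continuous. Since $k$ has characteristic $2$, we omit signs and Tate twists from cohomological formulas. We write $\varepsilon$ for the $2$-adic cyclotomic character and $\Fr_\ell$ for an arithmetic Frobenius element. A \emph{cone} is a closed subvariety of affine space that is stable under scaling. Its dimension is its affine dimension, and its degree is that of its projectivization.

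\section{Galois cohomology and auxiliary primes}\label{galois section}

In this section, we construct a matrix of linear forms from the cohomology of $\chi^{\pm1}$, and we realize its coefficients as Poitou--Tate pairings. We use the duality theorems of \cite[Chapter I]{milne}.

\subsection{Reflection}
Let $H^\pm=H^1(G,k(\chi^{\pm1}))$, and let $\Sha^\pm\subset H^\pm$ be the subspace of classes that are locally trivial at every place of $\Sigma$. Put
$$
n^\pm=\dim H^\pm,\qquad r=\min(\dim\Sha^+,\dim\Sha^-).
$$
Thus $h(\chi)=n^+$.

\begin{lem}\label{reflection}
We have $r\le n^\pm\le r+8$.
\end{lem}
\begin{proof}
The local $H^1$ of $k(\chi^{\pm1})$ vanishes at $\ell\mid N$, because inertia acts through a non-trivial character of odd order. It has dimension at most $3$ at $2$, and dimension $1$ at $\infty$. Hence $n^\pm\le\dim\Sha^\pm+4$.

Since $\chi$ is even and non-trivial, the global Euler characteristic formula gives $\dim H^2(G,k(\chi^{\pm1}))=n^\pm$. The locally trivial classes in this $H^2$ are dual to $\Sha^\mp$, so $\dim\Sha^\mp\le n^\pm$. Together, these inequalities give the lemma.
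\end{proof}

\subsection{A matrix of linear forms}\label{forms}
Choose an element $\sigma_0\in G$ in an inertia group at a prime dividing $N$, with $\chi(\sigma_0)\ne1$. Replacing it by its prime-to-$2$ part, we may assume that it topologically generates a group of order prime to $2$. Each class in $H^\pm$ has a unique representing cocycle that vanishes at $\sigma_0$. Choose bases $b_1,\dots,b_{n^+}$ of $H^+$ and $c_1,\dots,c_{n^-}$ of $H^-$ consisting of such cocycles, with $b_i\in\Sha^+$ and $c_i\in\Sha^-$ for $i\le r$.

Call a pair $(i,j)$ \emph{admissible} if $i\le r$ or $j\le r$, and let $g$ be the number of admissible pairs. For such a pair, $b_i\cup c_j$ is locally trivial at every place of $\Sigma$. A locally trivial class in $H^2(G,k)$ is zero, by duality and because $\Q$ has no unramified quadratic extension. We may therefore choose $1$-cochains $\phi_{ij},\phi'_{ij}\colon G\to k$ with
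$$
d\phi_{ij}=b_i\cup c_j,\qquad d\phi'_{ij}=c_j\cup b_i.
$$

Let $G'$ be the closed commutator subgroup of $G$. The $b_i$ and $c_j$ restrict to homomorphisms on $G'$. If $t=[s,s']$ with $s,s'\in G'$, then $b_i(t)=c_j(t)=0$ and
\begin{equation}\label{commutator}
\phi_{ij}(t)=\phi'_{ij}(t)=b_i(s)c_j(s')+b_i(s')c_j(s).
\end{equation}

\begin{lem}\label{generic}
There are commutators $t_1,\dots,t_g$ of this kind such that the linear forms
$$
L_{ji}=\sum_{m=1}^g\phi_{ij}(t_m)\,y_m\qquad((i,j)\text{ admissible})
$$
are a basis of $ky_1\oplus\dots\oplus ky_g$.
\end{lem}
\begin{proof}
We have $H^1(G/G',k(\chi^{\pm1}))=0$. So the restrictions of the $b_i$ to $G'$ are linearly independent, and so are those of the $c_j$. Conjugation by $\sigma_0$ acts on these two families by the distinct scalars $\chi(\sigma_0)^{\pm1}$. Hence the vectors $((b_i(s))_i,(c_j(s))_j)$, for $s\in G'$, span $k^{n^+}\oplus k^{n^-}$. By bilinearity, the right-hand sides of (\ref{commutator}) span $k^{n^+}\otimes k^{n^-}$. Now project to the admissible coordinates and choose a basis.
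\end{proof}

We fix the $t_m$ for the rest of the paper.

\subsection{Auxiliary primes}
Let $n\ge1$. Choose a finite quotient of $G$ through which $\chi$ and all of the above cochains factor, and whose field contains $\mu_{2^{n+3}}$ and $\sqrt\ell$ for every $\ell\mid N$. By the Chebotarev density theorem, there is a set $Q=\{q_1,\dots,q_g\}$ of distinct primes outside $\Sigma$ such that $\Fr_{q_m}=t_m\sigma_0$ in this quotient. We call $Q$ an \emph{auxiliary set of level $n$}.

The element $t_m\sigma_0$ is trivial in every abelian $2$-quotient of $G$. Therefore
$$
q_m\equiv1\pmod{2^{n+3}},\qquad\chi(q_m)=\chi(\sigma_0)\ne1,
$$
and every $\ell\mid N$ is a square modulo $q_m$. Let $G_Q$ be the Galois group of the maximal extension unramified outside $\Sigma\cup Q$, and let $\eta_m\colon G_Q\to\F_2$ be the character of $\Q(\sqrt{q_m})$. By quadratic reciprocity, $\eta_m$ is locally trivial at every place of $\Sigma$.

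The local cohomology of $k(\chi^{\pm1})$ at each $q_m$ vanishes. It follows that $H^1(G_Q,k(\chi^{\pm1}))=H^\pm$, and that $\eta_m\cup b_i$ and $\eta_m\cup c_j$ are locally trivial at every place of $\Sigma\cup Q$. Let $\langle\ ,\ \rangle$ be the $k$-valued Poitou--Tate pairing between locally trivial classes of $G_Q$ in degrees $2$ and $1$.

\begin{lem}\label{pairing}
We have $\langle\eta_m\cup b_i,c_j\rangle=\phi_{ij}(t_m)$ if $j\le r$, and $\langle\eta_m\cup c_j,b_i\rangle=\phi_{ij}(t_m)$ if $i\le r$.
\end{lem}
\begin{proof}
Suppose that $j\le r$. At each $v\in\Sigma\cup Q$, write $c_j=dx_v$ locally. Globally, $\eta_m\cup b_i\cup c_j=d(\eta_m\cup\phi_{ij})$. The description of the pairing by cochains \cite[Section I.4]{milne} gives
$$
\langle\eta_m\cup b_i,c_j\rangle=\sum_v\mathrm{inv}_v(\eta_m\cup\theta_v),\qquad\theta_v=\phi_{ij}+b_i\cup x_v.
$$
Here $\theta_v$ is a homomorphism from the decomposition group to $k$, unramified if $v\in Q$. The terms at $v\in\Sigma$ vanish because $\eta_m$ does. At $v\in Q-\{q_m\}$, both characters are unramified, so the term vanishes. The term at $q_m$ is $\theta_{q_m}(\Fr_{q_m})$, which equals $\phi_{ij}(t_m\sigma_0)$ because $b_i(t_m\sigma_0)=0$.

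On the closed subgroup generated by $\sigma_0$, the cochain $\phi_{ij}$ is a homomorphism, and so it is zero. Hence $\phi_{ij}(t_m\sigma_0)=\phi_{ij}(t_m)$. The second formula follows in the same way, using $\phi'_{ij}$ and (\ref{commutator}).
\end{proof}

\section{Hecke algebras and modular forms}

We work with forms that are supercuspidal at $2$. Congruences with Eisenstein series always exist for these forms, and their depth is bounded independently of the level.

\subsection{Quaternionic forms}
Let $\HH$ be the quaternion algebra over $\Q$ ramified at $2$ and $\infty$. Let $\mathfrak{P}$ be the maximal ideal of the maximal order of $\HH_2$, and put $U^i=1+\mathfrak{P}^i$. The pro-$2$ group $U^3$ does not contain $-1$, so it is torsion-free. Fix a non-trivial character
$$
\vartheta\colon U^3/U^4\cong\F_4\to\{\pm1\}.
$$
Conjugation by a cube root of unity in $\HH_2^\times$ does not preserve $\vartheta$. So an irreducible representation of $\HH_2^\times$ that contains $\vartheta$ has dimension greater than $1$. Up to unramified twist there are finitely many such representations, and they correspond to supercuspidal representations of $\GL_2(\Q_2)$ of conductor $2^5$ (see \cite[Section 56]{bh}).

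Consider the $\sO$-valued functions on $\HH^\times\backslash(\HH\otimes\A_f)^\times$ that transform by $\vartheta$ under $U^3$ and have level $\Gamma_0(N)$ and character $\chi$ away from $2$. By the Jacquet--Langlands correspondence, their systems of eigenvalues occur in $S_2(\Gamma_0(32N),\chi)$. Let $M$ be the Eisenstein component of this module, and put
$$
D=\rank_\sO M.
$$

\begin{lem}\label{seed}
We have $1\le D\ll\rank_\sO\h_\chi$, with an absolute implied constant.
\end{lem}
\begin{proof}
Since $\chi$ is primitive, the multiplicity of a system of eigenvalues in $M$ is at most the dimension of its local component at $2$. This dimension is bounded, which gives the second inequality.

For the first, we follow Serre \cite{serre}. A suitable multiple of an Eisenstein series of weight $2$, level $N$ and character $\chi$ reduces to a non-zero Katz eigenform modulo $2$ with eigenvalues $1+\chi(\ell)$. Divide it by the largest possible power of the Hasse invariant. This does not change the eigenvalues, and the resulting form does not vanish at all supersingular points. By Serre's description of those points, its restriction to them is a non-zero $\overline{k}$-valued eigenfunction on $\HH^\times\backslash(\HH\otimes\A_f)^\times$, with the same level and character away from $2$, that is invariant under $U^1$.

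The modulo $2$ reduction of $\vartheta$ is trivial. The level subgroup acts freely on this coset space, since its stabilizers are finite and embed in $U^3$. So all $k$-valued functions of the given level lift to $\sO$, and $M\ne0$.
\end{proof}

\subsection{Auxiliary level}
Let $Q$ be an auxiliary set of level $n$. Let $\Delta_m$ be the quotient of $(\Z/q_m\Z)^\times$ of order $2^n$, and let $\Delta=\prod\Delta_m$. We now take the level at $q_m$ to be the kernel of the usual map from $\Gamma_0(q_m)$ to $\Delta_m$. Let $M_Q$ be the summand of the Eisenstein component on which every $U(q_m)-1$ is topologically nilpotent. Let $T=T_Q$ be the $\sO$-algebra of endomorphisms of $M_Q$ generated by the diamond operators and the $T(\ell)$ for $\ell\notin\Sigma\cup Q$.

\begin{lem}\label{free}
The module $M_Q$ is free of rank $D$ over $\sO[\Delta]$.
\end{lem}
\begin{proof}
The group $\Delta$ acts freely on the relevant set of double cosets, again because $U^3$ is torsion-free. As $\sO[\Delta]$ is local, the summand $M_Q$ is free. Its rank is the $\sO$-rank of $M_Q^\Delta$.

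A form in the Eisenstein component cannot be special at $q_m$, since the ratio of its Frobenius eigenvalues is $\chi(q_m)\not\equiv1$. So the forms in $M_Q^\Delta$ are old at $Q$. Each eigenform in $M$ has exactly one stabilization with $U(q_m)\equiv1$ for all $m$, so the rank is $D$.
\end{proof}

The ring $T$ is local, reduced, and finite flat over $\sO$. Let $\m$ be its maximal ideal.

\subsection{Galois representations}
Let $\rho\colon G_Q\to\GL_2(T\otimes_\sO\overline{\Q}_2)$ be the product of the representations attached to the eigenforms. Each factor is irreducible, and the traces and determinants lie in $T$. We use the following properties, which follow from \cite{carayol}.
\begin{enumerate}
\item[(a)] We have $\det\rho=\varepsilon\chi\delta$, where $\delta\colon G_Q\to\Delta\to T^\times$ is given by the diamond operators. Indeed, the central character is trivial on $1+4\Z_2\subset U^4$, and $\chi\delta(-1)=1$, so it is unramified at $2$.
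\item[(b)] For $\ell\mid N$, the image of inertia has odd order.
\item[(c)] Let $\alpha_m\in T$ be the eigenvalue of $\rho(\Fr_{q_m})$ congruent to $\chi(q_m)$. For $\tau$ in inertia at $q_m$, we have $(\rho(\tau)-1)(\rho(\Fr_{q_m})-\alpha_m)=0$. Indeed, $\rho$ is locally a sum of two characters, and the one congruent to $1$ is unramified.
\end{enumerate}

Lift $\sigma_0$ to inertia in $G_Q$, and choose a basis such that
$$
\rho=\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad\rho(\sigma_0)=\begin{pmatrix}\chi(\sigma_0)&0\\0&1\end{pmatrix}.
$$
The traces of $\rho(\sigma)$ and $\rho(\sigma_0\sigma)$ show that $a$ and $d$ take values in $T$, with $a\equiv\chi$ and $d\equiv1$ modulo $\m$. Let $B$ and $C$ be the $T$-modules generated by the values of $b$ and $c$. They are finitely generated, by compactness. Since $b(\sigma)c(\tau)=a(\sigma\tau)-a(\sigma)a(\tau)$, the product $I=BC$ is an ideal contained in $\m$. It has finite index, by irreducibility.

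Modulo $I$, the functions $a$ and $d$ are characters, and $d$ has $2$-power order. By (b), $d$ is unramified at $N$. The lower right entry of (c) shows that it is unramified at $Q$. So $d$ factors through $\Gal(\Q(\mu_{2^\infty})/\Q)=\Z_2^\times$, and defines a homomorphism
$$
\Lambda=\Z_2[[\Z_2^\times]]\to T/I.
$$
Let $w_1,w_2\in T$ lift the images of $[-1]-1$ and $[5]-1$, and put $\fu=(2,w_1,w_2)$. Let $1+y_m\in T$ be the image of a generator of $\Delta_m$. The $\sO$-algebra $T/I$ is generated by the values of $d$ and $\det\rho$. Therefore
\begin{equation}\label{generators}
\m=(y_1,\dots,y_g)+\fu+I.
\end{equation}

\subsection{The depth of the congruence}

\begin{prop}\label{depth}
There is an absolute constant $m_0$ such that $\fu^{m_0}\subset I$.
\end{prop}
\begin{proof}
By \cite{carayol}, the Weil--Deligne representation at $2$ of each of our eigenforms is irreducible, and its restriction to inertia belongs to a fixed finite list. So there is a finite extension $F/\Q_2$, independent of $\chi$ and $Q$, over which the associated abelian varieties have good reduction. A power of Frobenius acts as a scalar in each of these representations, so all slopes of the reductions are $1/2$.

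Call a finite $\Gal(\overline F/F)$-module \emph{supersingular} if it embeds in $\sG(\overline F)$, where $\sG$ is a connected $2$-divisible group over $\sO_F$ with connected dual. This class is closed under finite sums, submodules, quotients and Cartier duality. The module $T/I$, with action $d$, is the quotient of the stable lattice $B\oplus T$ by $B\oplus I$. Hence it is supersingular.

Let $J$ be the intersection of all open ideals $J'\subset\Lambda$ such that $\Lambda/J'$, with its natural Galois action, is supersingular. Then $J$ maps to zero in $T/I$, and it is enough to show that $\Lambda/J$ is finite. If it is not, it has a quotient $\Lambda'$ that is a domain of dimension $1$. By compactness, every finite quotient of $\Lambda'$ is supersingular. There are two cases.

Suppose that $\Lambda'$ has characteristic $2$, so that $\Lambda'=\F_2[[1+4\Z_2]]$. By Fontaine \cite[Th\'eor\`eme A]{fontaine}, some upper ramification subgroup of $\Gal(\overline F/F)$ acts trivially on all finite flat group schemes over $\sO_F$ that are killed by $2$. This subgroup has open image in $\Z_2^\times$, so it does not act trivially on $\Lambda'$. This is a contradiction.

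Suppose that $\Lambda'$ is finite flat over $\Z_2$. Each $\Lambda'/2^i$ extends to a finite flat group scheme, so $\Lambda'$ is the Tate module of a $2$-divisible group \cite[Proposition 2.3.1]{raynaud}. It is therefore Hodge--Tate with weights in $\{0,1\}$ \cite{tate}. A character of $\Z_2^\times$ has the form $x\mapsto x^s$ near $1$, and here $s\in\{0,1\}$. So, for some finite $F'/F$, the group $\Gal(\overline F/F')$ acts on $\Lambda'$ trivially or by $\varepsilon$. Dualizing if necessary, we find for every $i$ a connected $2$-divisible group with a point of order $2^i$ over $\sO_{F'}$. But the torsion of a formal group over $\sO_{F'}$ has exponent bounded in terms of $F'$ alone. This is again a contradiction.
\end{proof}

\section{Relationship between the Hecke and Galois sides}\label{proof section}

We now show that the linear forms $L_{ji}$ give relations in $T$, and we pass to the limit over $Q$.

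\subsection{The key equations}
Put $\fa=I+\fu+\m^2$. Since $2\in\fa$, the element $L_{ji}(y_1,\dots,y_g)$ is well defined in $T/\fa$.

\begin{prop}\label{equations}
There are matrices $Z$, $A$ and $A'$ over $T$, of sizes $n^+\times n^-$, $r\times n^+$ and $n^-\times r$, with the following properties.
\begin{enumerate}
\item The entries of $Z$ generate $I$, and its $2\times2$ minors vanish.
\item $AZ=0$ and $ZA'=0$.
\item The entries of $A$ and $A'$ in position $(j,i)$ are congruent to $L_{ji}$ modulo $\fa$.
\end{enumerate}
\end{prop}
\begin{proof}
Modulo $\fa$, we have $d=1$ and $a=\det\rho=\chi\cdot(1+\sum_m\eta_my_m)$. Hence
\begin{equation}\label{cocycle}
b(\sigma\tau)=b(\sigma)+\chi(\sigma)\Big(1+\sum_m\eta_m(\sigma)y_m\Big)b(\tau)\quad\text{in }B/\fa B.
\end{equation}
In particular, $b$ modulo $\m B$ is a cocycle for $\chi$ that vanishes at $\sigma_0$. So there are $\beta_i\in B$ with $b\equiv\sum_ib_i\beta_i$ modulo $\m B$. They generate $B$, by Nakayama's lemma.

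In the $k$-vector space $B/\fa B$, write $b=\sum_ib_i\beta_i+e$, where $e$ takes values in $\m B/\fa B$. Then (\ref{cocycle}) says that
$$
de=\sum_{m,i}(\eta_m\cup b_i)\,y_m\beta_i.
$$
The right-hand side is thus zero in $H^2(G_Q,k(\chi))\otimes_k\m B/\fa B$. We pair it with $c_j$, for $j\le r$, and apply Lemma \ref{pairing}. This gives $\sum_iL_{ji}\beta_i=0$ in $B/\fa B$. So there are $A_{ji}\equiv L_{ji}\pmod\fa$ with $\sum_iA_{ji}\beta_i=0$ in $B$.

The function $c/a$ satisfies (\ref{cocycle}) in $C/\fa C$, with $\chi^{-1}$ in place of $\chi$. The same argument gives generators $\gamma_j$ of $C$ and, for $i\le r$, relations $\sum_j\gamma_jA'_{ji}=0$ with $A'_{ji}\equiv L_{ji}\pmod\fa$. We take $Z=(\beta_i\gamma_j)$.
\end{proof}

\subsection{Patching}
Let $S=\sO[[y_1,\dots,y_g]]$ and $\overline S=W(\overline k)[[y_1,\dots,y_g]]$.

\begin{prop}\label{patch}
There is a local domain $R\supset\overline S$, finite over $\overline S$ of degree at most $D$, with elements $w_1,w_2$ and matrices $Z,A,A'$ such that the following holds. If $I$ is the ideal generated by the entries of $Z$ and $\fu=(2,w_1,w_2)$, then (\ref{generators}) and the conclusions of Propositions \ref{depth} and \ref{equations} hold in $R$.
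\end{prop}
\begin{proof}
For each $n$, choose an auxiliary set $Q_n$ of level $n$. By Lemma \ref{free}, we may regard $T_{Q_n}$ as a subalgebra of $\Mat_D(S/\mathfrak b_n)$, where $\mathfrak b_n=((1+y_m)^{2^n}-1)_m$. By (\ref{generators}), it is generated over $S$ by $w_1,w_2$ and the $Z_{ij}$. By the Cayley--Hamilton theorem, it is spanned by the monomials in these generators with all exponents less than $D$.

Propositions \ref{depth} and \ref{equations} amount to a finite list of polynomial identities that does not depend on $n$. These involve the generators and finitely many other elements, namely the entries of $A$ and $A'$ and the coefficients that express the required ideal memberships. Write each of the other elements as an $S$-linear combination of the above monomials, and lift the generators to $\Mat_D(S)$. Since $S$ is compact, the lifts and the coefficients converge along a subsequence. Since $\mathfrak b_n\to0$, the limits commute and satisfy the same identities.

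Let $R_0\subset\Mat_D(\overline S)$ be the $\overline S$-algebra generated by the limits. The generators are nilpotent modulo the maximal ideal of $\overline S$, so $R_0$ is local and satisfies (\ref{generators}). It is finite and torsion-free over $\overline S$. Let $R$ be its quotient by a minimal prime. Then $\overline S\subset R$, and the fraction field of $R$ acts on a non-zero quotient of $\mathrm{Frac}(\overline S)^D$. So its degree is at most $D$.
\end{proof}

\subsection{The proof of Theorem \ref{main}} We recall the statement.

\begin{main}
We have $\rank_\sO\h_\chi\ge c_0\,9^{h(\chi)}/(h(\chi)+1)^{39}$ for an absolute constant $c_0>0$.
\end{main}
\begin{proof}
By Lemmas \ref{reflection} and \ref{generic}, the ring $R$ of Proposition \ref{patch} satisfies the hypotheses of Theorem \ref{algebra} in the Appendix. Hence $D\gg9^r/r^{39}$ once $r$ exceeds an absolute constant. For smaller $r$ we use $D\ge1$. The theorem follows from Lemma \ref{seed} and the inequalities $r\le h(\chi)\le r+8$.
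\end{proof}

\section{Application to class groups}\label{applications}

\begin{proof}[Proof of Corollary \ref{gen cor}]
By Nakayama's lemma, the number of generators of $X$ is the maximum of $\dim_k\Hom_{\Gal(K_\infty/\Q)}(X,k(\chi))$ over the characters $\chi$ of $K$. The trivial character contributes nothing, because the fields $\Q(\mu_{2^i})$ have odd class number.

For $\chi\ne1$, all cohomology of $\Gal(K_\infty/\Q)$ with coefficients in $k(\chi)$ vanishes. So each such homomorphism extends uniquely to a class in $H^1(\Q,k(\chi))$. This class is unramified at odd primes, because their ramification indices in $K_\infty$ are odd. The dimension is therefore at most $h(\chi)$, and we apply Theorem \ref{log thm}. The same proof works for $\Cl(K)\otimes\Z_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{torsion cor}]
By Theorem \ref{main}, $h(\chi)\le(\delta+\epsilon)\log_9N+O_\epsilon(1)$. Let $K$ have degree $n$ and conductor $f$, and let $\omega(f)$ be the number of prime factors of $f$. Let $G_f$ be the Galois group of the maximal extension of $\Q$ unramified outside $2f\infty$. By Shapiro's lemma,
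$$
\dim\Cl(K)[2]\le\dim H^1(G_f,\overline{\F}_2[\Gal(K/\Q)]).
$$

The composition factors of the coefficient module are the reductions of the $n$ characters $\xi$ of $K$. The reduction of $\xi$ is that of its odd-order part $\chi$, whose conductor divides that of $\xi$. Allowing ramification at one more odd prime increases $\dim H^1$ by at most $1$. So $\xi$ contributes at most $h(\chi)+\omega(f)$ if $\chi\ne1$, and at most $2+\omega(f)$ if $\chi=1$. The conductor-discriminant formula gives
$$
\dim\Cl(K)[2]\le(\delta+\epsilon)\log_9|\Disc K|+n(\omega(f)+O_\epsilon(1)).
$$

For each $\ell\mid f$, the characters whose conductor at $\ell$ is not maximal form a proper subgroup. Hence $|\Disc K|\ge f^{n/2}$, and the last term is at most $\epsilon\log|\Disc K|$ when $f$ is large. Only finitely many fields remain.
\end{proof}

\appendix
\section{Some commutative algebra}

In this appendix, $k$ is any algebraically closed field of characteristic $2$. Let $r\le n^\pm\le r+8$, and let $L_{ji}$, for $(i,j)$ admissible as in Section \ref{forms}, be a basis of the linear forms in $y_1,\dots,y_g$.

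\begin{thm}\label{algebra}
Let $(R,\m)$ be a local domain that contains $W(k)[[y_1,\dots,y_g]]$ and is finite of degree $D$ over it. Let $\fu=(u_1,u_2,u_3)$ and $I$ be ideals with
$$
\m=(y_1,\dots,y_g)+\fu+I,\qquad\fu^{m_0}\subset I.
$$
Suppose that there are matrices $Z,A,A'$ over $R$ that satisfy (1)--(3) of Proposition \ref{equations}. If $r$ is sufficiently large in terms of $m_0$, then
$$
D\ge\frac{9^{r-5}}{2^{19}\,r^{39}}.
$$
\end{thm}

We first show that $Z$ is visible on the tangent cone of $R$. We then compare that cone with a conormal variety.

\subsection{Kernels of generic matrices}

\begin{lem}\label{height}
Let $V\subset\A^e$ be an irreducible cone of positive dimension and of codimension $\kappa$. Let $A$ be an $s\times n$ matrix, with $s<n$, whose entries are linearly independent linear forms on $\A^e$. Let $\Gamma$ be a $\Q$-graded domain that contains the graded ring $k[V]$ and is integral over it. If $Av=0$ for a non-zero vector $v$ whose entries lie in $\Gamma_\mu$, then
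$$
\left\lfloor\frac{s}{n-s}\right\rfloor\le\kappa+(\kappa+1)\mu.
$$
\end{lem}
\begin{proof}
Use the entries of $A$ as coordinates, so that $\A^e=\Mat_{s\times n}\times\A^{e'}$. Let $P(\lambda)$ be a block diagonal $s\times n$ matrix with $n-s$ blocks. We take each block to have size $a\times(a+1)$, with $a\ge\lfloor s/(n-s)\rfloor$, and to impose the equations $x_{i+1}=\lambda x_i$.

Let $N_0,\dots,N_\kappa\in\Mat_n$ and $E_0,\dots,E_\kappa\in\A^{e'}$ have independent indeterminate entries. Let $K$ be an algebraic closure of the field that they generate, and let $\Omega$ be an algebraic closure of $K(\lambda)$. Let $\mathrm{ht}$ be the logarithmic height on projective space over $\Omega$, normalized by $\mathrm{ht}(1:\lambda)=1$. A non-zero vector in the kernel of $P$ has a block proportional to $(1,\lambda,\dots,\lambda^a)$, so its height is at least $\lfloor s/(n-s)\rfloor$. We will find one of height at most $\kappa+(\kappa+1)\mu$.

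The coordinates of the points $\Phi_i=(PN_i,E_i)$ are algebraically independent over $k(\lambda)$. So their span meets $V$ in finitely many lines, and none of these lies in a proper subcone defined over $k$. Let $t^{(j)}\in\PP^\kappa(\Omega)$ be the coordinates of these lines in the basis $(\Phi_i)$.

Evaluate the Chow form of $V$ on the hyperplane $\sum\xi_it_i=0$ of this span. The Pl\"ucker coordinates of the hyperplane are linear in $\xi$ and have degree at most $\kappa$ in $\lambda$. We obtain a non-zero polynomial over $K$, of degree $\deg V$ in $\xi$ and of degree at most $\kappa\deg V$ in $\lambda$. Over $\Omega$, it is a product of the linear forms $\sum\xi_it_i^{(j)}$. By Gauss's lemma, one of the points $t=t^{(j)}$ has $\mathrm{ht}(t)\le\kappa$. Scale one of its coordinates to be $1$, and put $x=\sum t_i\Phi_i$. Then $\mathrm{ht}(x)\le\kappa+1$.

Extend evaluation at $x$ to a homomorphism $\Gamma\to\Omega$. Each non-zero entry of $v$ satisfies a homogeneous integral equation over $k[V]$ with non-zero constant term. It follows that $v(x)\ne0$, and that $\|v(x)\|\le\|x\|^\mu$ at every place. So $\mathrm{ht}(v(x))\le(\kappa+1)\mu$. The vector $v'=\sum t_iN_iv(x)$ satisfies $Pv'=0$ and has the required bound on its height, provided that it is non-zero.

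To see that $v'\ne0$, add rows $P'$ to $P$ to make an invertible matrix over $k(\lambda)$. The entries of the $P'N_i$ are algebraically independent over $k(\lambda,\Phi_0,\dots,\Phi_\kappa)$, whereas $t$ and $v(x)$ are algebraic over that field. Hence $P'v'\ne0$.
\end{proof}

\subsection{The conormal variety}
We use two standard facts about the degree of an irreducible cone (see \cite[Chapter 8]{fulton}). It does not increase on passing to an irreducible component of a linear section, or to the closure of the image under a linear map.

Let $X_t\subset\Mat_t\times\Mat_t$ be the closure of
$$
\{(A,Z):\ \rank Z=1,\ AZ=ZA=0\}.
$$
It is an irreducible cone of dimension $(2t-1)+(t-1)^2=t^2$.

\begin{lem}\label{degree}
We have $\deg X_t\ge9^{t-1}/(2t^3)$.
\end{lem}
\begin{proof}
The cone $X_t$ is the birational image of the vector bundle $E=\sO(-1,-1)\oplus E'$ on $\PP^{t-1}\times\PP^{t-1}$. Here $E'$ consists of the matrices that kill a given column vector and a given row vector. There is an exact sequence
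$$
0\to E'\to\sO^{t^2}\to\sO(1,0)^t\oplus\sO(0,1)^t\to\sO(1,1)\to0.
$$
So $\deg X_t$, which is the top Segre class of $E$, is the coefficient of $x^{t-1}y^{t-1}$ in
$$
\frac{(1+x)^t(1+y)^t}{1-(x+y)^2}.
$$
All terms in the expansion are non-negative. For $0\le i<t$, we get
$$
\deg X_t\ge\binom{2i}{i}\binom{t}{i+1}^2\ge\frac1{2t}\left(2^i\binom{t}{i+1}\right)^2.
$$
The lemma follows because $\sum_i2^i\binom{t}{i+1}=(3^t-1)/2\ge3^{t-1}$.
\end{proof}

\begin{lem}\label{sweep}
Let $V\subset X_r$ be an irreducible cone of codimension at most $18$, on which $Z$ is not identically zero. Then $\deg V\ge9^{r-5}/(2^{19}r^{39})$.
\end{lem}
\begin{proof}
Let $(\gamma,\gamma')\in\GL_r\times\GL_r$ act by $(A,Z)\mapsto(\gamma'A\gamma^{-1},\gamma Z\gamma'^{-1})$. This group is generated by its elementary one-parameter subgroups and those that scale a single coordinate. Each of these acts by Laurent polynomials with exponents in $\{-1,0,1\}$.

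Suppose that one of them does not preserve $V$, and let $V'$ be the closure of the union of the translates of $V$. Then $\dim V'=\dim V+1$. Expanding in the parameter gives an injection of $k[V']_m$ into the sum of $2m+1$ copies of $k[V]_m$. Comparing Hilbert polynomials, we find
$$
\deg V'\le2\dim V\cdot\deg V\le2r^2\deg V.
$$
After at most $18$ such steps, we reach a stable irreducible cone $V''$ with $\deg V''\le(2r^2)^{18}\deg V$.

The orbits in $X_r$ with $Z\ne0$ are classified by the rank of $A$. The orbit with $\rank A=t-1$ has codimension $(r-t)^2$. So $V''$ is the closure of such an orbit, with $t\ge r-4$. If we set all entries outside the upper left $t\times t$ blocks equal to zero, we obtain a linear section of $V''$ that has $X_t$ as a component. Now apply Lemma \ref{degree}.
\end{proof}

\subsection{The proof of Theorem \ref{algebra}}
The ring $R$ has dimension $g+1$. Its multiplicity is at most that of the ideal $(2,y_1,\dots,y_g)$, which is $D$. The given generators of $\m$ embed the tangent cone $\mathrm{Spec}(\gr_\m R)$ in $\A^g\times\A^3\times\Mat_{n^+\times n^-}$, with coordinates $(y,u,Z)$. Each irreducible component has dimension $g+1$ and degree at most $D$.

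\subsubsection{A component on which $Z\ne0$}
We use the Rees valuations $\nu$ of $\m$, normalized by $\nu(\m)=1$ \cite[Chapter 10]{hs}. For each $\nu$, the image of $\gr_\m R$ in the graded domain $\gr_\nu R$ is the coordinate ring of a component $V_\nu$ of the tangent cone. If $\mu\in\Q$ and $\nu(x)\ge\mu$ for all $\nu$, then $x$ satisfies an equation $x^e+a_1x^{e-1}+\dots+a_e=0$ with $a_i\in\m^{\lceil i\mu\rceil}$.

Choose $\nu$ for which $\mu=\nu(I)$ is minimal. Since $\dim V_\nu>g$, either $\nu(I)=1$ or $\nu(\fu)=1$. In both cases $\mu\le m_0$.

Suppose that $\mu>1$. Then $V_\nu$ is a cone of codimension $2$ in $\A^g\times\A^3$. By the minimality of $\mu$, the degree $\mu$ parts of the entries of $Z$ in $\gr_\nu R$ are integral over $k[V_\nu]$, and they are not all zero. The degree $1$ part of $A_{ji}$ is $L_{ji}$ plus a linear form in $u$. We apply Lemma \ref{height} to the first $r-1$ rows of this matrix and a non-zero column of the degree $\mu$ part of $Z$. It gives $\lfloor(r-1)/9\rfloor\le2+3m_0$, which is false for large $r$.

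So $\mu=1$, and $Z$ is not identically zero on $V_0=V_\nu$.

\subsubsection{A degeneration}
On $V_0$, the $2\times2$ minors of $Z$ vanish, and so do the quadratic parts of the equations $AZ=0$ and $ZA'=0$. Consider the normal cone of $V_0$ along $Z=0$. It has pure dimension $g+1$ and the same Hilbert function as $V_0$. Let $V_1$ be one of its components.

Then $\deg V_1\le D$, and $V_1$ is stable under separate scalings of $(y,u)$ and $Z$. It is not contained in $Z=0$, because $V_0\cap\{Z=0\}$ has smaller dimension. Passing to the normal cone removes from the equations $AZ=0$ and $ZA'=0$ the terms that are quadratic in $Z$. So a point of $V_1$ with $Z=(\beta_i\gamma_j)\ne0$ satisfies
\begin{equation}\label{linear}
\sum_i(L_{ji}+\ast)\beta_i=0\quad(j\le r),\qquad\sum_j\gamma_j(L_{ji}+\ast)=0\quad(i\le r),
\end{equation}
where each $\ast$ is a linear form in $u$.

\subsubsection{A linear section}
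Projectivizing $Z$ in $V_1$ gives an irreducible variety
$$
Y\subset\A^{g+3}\times\PP^{n^+-1}\times\PP^{n^--1}
$$
of dimension $g$. Fix $(\beta,\gamma)$, and regard (\ref{linear}) as $2r$ linear equations in $(y,u)$. Since the $L_{ji}$ are independent, a dependence among these equations with coefficient vectors $(a,a')$ satisfies $a\otimes\beta=\gamma\otimes a'$. So the equations have rank at least $2r-1$.

The image $Y_0$ of $Y$ in the product of projective spaces thus has dimension at least $2r-4$, and codimension at most $18$. Because $Y$ is stable under scaling of $(y,u)$, the image $Y_0$ is its fiber over the origin. In particular, $Y_0$ is closed.

Now impose the conditions $\beta_i=0$ and $\gamma_j=0$ for $i,j>r$, and $u=0$. There are at most $19$ of them. The class of $Y_0$ is a non-zero, non-negative combination of monomials of degree at most $18$ in the two hyperplane classes. So $Y_0$ meets $\PP^{r-1}\times\PP^{r-1}$ if $r\ge19$. The section of $Y$ is then non-empty, and its components have dimension at least $g-19$.

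One of these gives a component $V_2$ of a linear section of $V_1$, with $\dim V_2\ge g-18$, on which $Z$ is not identically zero. Project $V_2$ to the coordinates $L_{ji}$ and $Z_{ij}$ with $i,j\le r$, and let $V_3$ be the closure of the image. By (\ref{linear}), $V_3\subset X_r$. We have
$$
\dim V_3\ge g-18-(g-r^2)=r^2-18,\qquad\deg V_3\le\deg V_2\le\deg V_1\le D.
$$
The theorem now follows from Lemma \ref{sweep}. \qed

\end{document}
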